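\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\def\bC{{\mathbb C}}
\def\bD{{\mathbb D}}
\def\bP{{\mathbb P}}
\def\bN{{\mathbb N}}
\def\bQ{{\mathbb Q}}
\def\cO{{\mathcal O}}
\def\eps{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Supp}{Supp}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{A Schwarz lemma for orbifold surfaces of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
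We prove that every projective orbifold surface of general type is Kobayashi hyperbolic modulo a curve. No inequality between Chern numbers is assumed, the multiplicities are the non-classical ones, and klt singularities are allowed. We deduce that the Kobayashi pseudodistance of a projective manifold separates the general fibres of any fibration of general type onto a surface.
\end{abstract}

\maketitle

\section{Introduction}

A variety of general type is expected to be hyperbolic away from a proper subvariety. This expectation has a weak form, about entire curves, and a strong form, about discs. Campana \cite{C04}, \cite{C11} extended both to orbifolds $(X,\Delta)$, where $\Delta=\sum_i(1-\frac1{m_i})C_i$ and $2\le m_i\le\infty$.

Suppose that $(X,\Delta)$ is smooth, so that $X$ is a manifold and $\Supp\Delta$ has normal crossings. A holomorphic map from a Riemann surface to $X$ is an \emph{orbifold morphism} if its image is not in $\Supp\Delta$ and each of its intersections with $C_i$ has multiplicity at least $m_i$. Divisibility by $m_i$ is not required; this is the non-classical convention. The Kobayashi pseudodistance $d_{(X,\Delta)}$ is the largest pseudodistance on $X\setminus\lfloor\Delta\rfloor$ for which orbifold morphisms from the Poincar\'e disc $\bD$ do not increase distances. The strong form reads as follows.

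\begin{conjecture}[Lang, Campana]\label{conj}
Let $(X,\Delta)$ be a smooth projective orbifold with $K_X+\Delta$ big. There is a proper algebraic subset $Y$ such that $d_{(X,\Delta)}$ is a distance on $X\setminus Y$.
\end{conjecture}

For curves, see \cite{CW}. For surfaces, Rousseau \cite[Theorem A]{Rou} obtained the weak form when the orbifold Chern numbers satisfy $c_1^2>c_2$: all orbifold entire curves then lie in a proper subvariety. His proof rests on symmetric differentials and on McQuillan's work \cite{McQ}; see also \cite{CDR}. Very recently Guo, Hou and Xie proved the Green--Griffiths--Lang conjecture for logarithmic surfaces \cite{GHX1}, and then the following second main theorem. For a discrete set $S\subset\bC$ we write $N(r,S)=\int_1^r\#\{z\in S:|z|<t\}\,dt/t$.

\begin{theorem}[{\cite[Theorem 1.2]{GHX2}}]\label{smt}
Let $D$ be a reduced simple normal crossing divisor on a smooth projective surface $X$, let $A$ be ample and $\eps>0$. There is a proper algebraic subset $Z_\eps\supset D$ such that every non-constant entire curve $f$ not contained in $Z_\eps$ satisfies
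$$T_f(r,K_X+D)\le N(r,f^{-1}(D))+\eps\, T_f(r,A)$$
outside a set of radii of finite measure.
\end{theorem}

This removes the Chern inequality from Rousseau's theorem, so the weak form is now known for surfaces. We prove the strong form.

\begin{thma}
Let $(X,\Delta)$ be a smooth projective orbifold surface of general type, with a hermitian metric on $X$. There are constants $C,N>0$ and a set $Y$, the union of $\Supp\Delta$ and finitely many rational or elliptic curves, with the following properties.
\begin{enumerate}
\item Every orbifold morphism $f:\bD\to(X,\Delta)$ satisfies
\begin{equation}\label{schwarz}
\dist(f(0),Y)^N\,\|f'(0)\|\le C .
\end{equation}
\item If $p\ne q$, then $d_{(X,\Delta)}(p,q)>0$ unless both points lie in $Y$.
\item Every orbifold morphism from the punctured disc $\bD^*$ whose image is not in $Y$ extends holomorphically to $\bD$.
\end{enumerate}
In particular, Conjecture \ref{conj} holds in dimension two.
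\end{thma}

Here $\dist(\cdot,\emptyset)=1$. Estimate \eqref{schwarz} clearly forces all orbifold entire curves into $Y$. There are two obstacles to arguing in the other direction. First, the entire curve given by Brody's lemma \cite{Br} may lie in $Y$, which is no contradiction. Second, multiplicities are lost when bubbles form. For instance, the discs $z\mapsto(z,\eps z/(z-\eps))$ in $\bP^2$ meet the line $x+y=0$ only at $z=0$, where they are tangent to it, whereas their limit $z\mapsto(z,0)$ is transverse to it. So a limit of orbifold discs need not be an orbifold curve, and Theorem \ref{smt} alone does not constrain it. Most of our work goes into this second point.

For klt pairs, the results of \cite{Rou} on non-classical curves assume $c_1^2>c_2$ and also that the curves avoid certain singular points. Question 6.4 of that paper asks whether the second restriction is necessary. Neither one is.

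\begin{thmb}
Let $(X,\Delta)$ be a projective log canonical orbifold surface of general type which is klt outside $\lfloor\Delta\rfloor$. Then the three conclusions of Theorem A hold, for all non-classical orbifold morphisms, with some proper algebraic subset $Y$.
\end{thmb}

Non-classical multiplicities are those that arise on the base of a fibration. This gives an application in every dimension.

\begin{thmc}
Let $Z$ be a projective manifold and $\varphi:Z\dashrightarrow X$ a fibration of general type onto a projective surface. There is a proper algebraic subset $Y\subset X$ such that $d_Z(p,q)>0$ whenever $\varphi(p)$ and $\varphi(q)$ are defined, distinct and outside $Y$. In particular, a projective threefold which is not of general type and has $d_Z\equiv0$ is special in the sense of Campana.
\end{thmc}

Theorem \ref{smt} is an essential input, and we use it only as stated. The set $Y$ and the constants are not effective. Conjecture \ref{conj} is not proved here in dimension three or more.

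Earlier theorems on hyperbolicity modulo a subvariety include those of McQuillan \cite{McQ2}, for surfaces with $c_1^2>c_2$, and of Yamanoi \cite{Yam}, for subvarieties of abelian varieties. The closest work is \cite{GHX1}, which contains disc estimates and a big Picard theorem in the logarithmic case. From it we take the idea of studying limits of discs of locally bounded area, and of passing a jet differential to such limits by the maximum principle. There the algebraic limits are controlled by Witt jet estimates due to OpenAI. Our argument is different. We show that a large bubble forces a high contact between two solutions of one differential equation, and that such contacts are rare.

Section 2 sets up a birationally flexible version of the problem. Sections 3, 4 and 5 provide three independent tools: a jet differential, a metric near the boundary, and a lemma on formal solutions of differential equations. They are combined in section 6 to show that all limits of orbifold discs lie in one curve. Theorems A, B and C are proved in sections 7, 8 and 9.

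\section{Orbifolds as weighted pairs}

We write $\bD_r=\{|z|<r\}$ and $dd^c=\frac{i}{2\pi}\partial\bar\partial$. Riemann surfaces are connected, and entire curves are non-constant.

\begin{definition}
A \emph{weighted pair} $(X,D,E)$ consists of a smooth projective surface $X$, a reduced simple normal crossing divisor $D=\sum D_i$ and a divisor $E=\sum a_iD_i$ with rational \emph{weights} $a_i\ge0$. It is of \emph{general type} if $L:=K_X+D-E$ is big. A holomorphic map $f$ from a Riemann surface to $X$, with image not in $D$, is \emph{admissible at $p$} if $f(p)\notin D$ or $\ord_pf^*E\ge1$. It is \emph{admissible} if this holds at every point.
\end{definition}

\begin{example}\label{orb}
If $D=\sum C_i$ and $a_i=1/m_i$, then $L=K_X+\Delta$ and orbifold morphisms are admissible. If some $C_i$ has nodes, we blow them up and replace $D$ by its reduced total transform and $E$ by its pull-back. Then $L$ is replaced by its pull-back too.
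\end{example}

Let $\pi:X'\to X$ be a birational morphism of smooth projective surfaces. Let $D'$ be a simple normal crossing divisor containing $\pi^{-1}(D)$ and the exceptional locus. The integral divisor $R=K_{X'}+D'-\pi^*(K_X+D)$ is effective and supported on $D'$, and $R\ge D'$ over $X\setminus D$. Put $E'=\pi^*E+R$. We call $(X',D',E')$ a \emph{modification}. It has the following properties.
\begin{itemize}
\item $K_{X'}+D'-E'=\pi^*L$.
\item If $f$ is admissible at $p$ and its image is not in $\pi(D')$, then its lift $\tilde f$ is admissible at $p$.
\item The blow-up of a point of $D$ has an exceptional curve of weight $a_i+1$ if the point lies on $D_i$ alone, and of weight $a_i+a_j$ if it lies on $D_i\cap D_j$.
\end{itemize}
In particular, blowing up a smooth point of $D$ removes the condition of admissibility over that point.

Theorems A, B and C will follow from the next statement.

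\begin{theorem}\label{main}
Let $(X,D,E)$ be a weighted pair of general type. There are a proper algebraic subset $Y\supset D$ and constants $C,N$ such that \eqref{schwarz} holds for all admissible $f:\bD\to X$. Admissible maps $\bD^*\to X$ with image not in $Y$ extend holomorphically to $\bD$.
\end{theorem}

Call a weighted pair \emph{normalized} if $L$ is ample, all weights are positive, and $a_i+a_j\ge1$ whenever two components $D_i$ and $D_j$ meet. Admissibility is then automatic over the crossing points.

\begin{lemma}\label{norm}
It suffices to prove Theorem \ref{main} for normalized pairs.
\end{lemma}

\begin{proof}
We may pass to a modification, since $\pi$ is Lipschitz and \eqref{schwarz} is trivial for discs in $Y$. We may also increase the weights as long as $L$ stays big.

Write $L\sim_\bQ A+F_0$ with $A$ ample and $F_0$ effective. Take a log resolution $\pi$ of $D+F_0$, with $D'$ the preimage of its support, and an effective exceptional $\bQ$-divisor $F$ with $\pi^*A-F$ ample. Adding $\pi^*F_0+F+\eps D'$ to $E'$, with $\eps>0$ small, makes the class ample and the weights positive. Blowing up all crossing points then raises the least sum $a_i+a_j$ by at least the least weight. After finitely many such steps these sums are at least $1$. Adding a small exceptional divisor to the weights restores ampleness.
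\end{proof}

We shall use Theorem \ref{smt} in the following form.

\begin{lemma}\label{bad}
Let $(X,D,E)$ be of general type. There is a proper algebraic subset containing $D$ such that every entire curve $g$ not contained in it satisfies $T_g(r,L)\le 2N(r,S_g)$ outside a set of finite measure. Here $S_g$ is the set of points where $g$ is not admissible. In particular, this subset contains all admissible entire curves.
\end{lemma}

\begin{proof}
The first main theorem gives $N(r,g^{-1}(D)\setminus S_g)\le T_g(r,E)+O(1)$. By Theorem \ref{smt}, $T_g(r,L)\le N(r,S_g)+\eps T_g(r,A)+O(1)$. Since $L$ is big, $T_g(r,A)\le C\,T_g(r,L)+O(1)$ unless $g$ lies in a fixed curve. Take $\eps=1/(3C)$.
\end{proof}

\section{Orbifold jet differentials}

Let $E^{GG}_{k,m}\Omega_{(X,D)}$ be the bundle of logarithmic jet differentials of order $k$ and weighted degree $m$ (\cite{GG}, \cite{DL}). The orbifold jet bundles of \cite{CDR} can fail to have sections for pairs of general type. We ask only for holomorphy along admissible maps, and then sections always exist.

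\begin{theorem}\label{jet}
Let $(X,D,E)$ be normalized. There are $k,m\ge1$, an ample line bundle $A$ and a non-zero $P\in H^0(X,E^{GG}_{k,m}\Omega_{(X,D)}\otimes A^{-1})$ such that $P(f)$ is holomorphic for every admissible $f:\bD\to X$.
\end{theorem}

The proof uses the concentration of the degrees of a typical jet monomial. This goes back to Demailly \cite{Dem}. It is used in \cite[\S\S1.4, 2]{GHX2}, following OpenAI, to obtain truncation at level one.

\begin{proof}
Put $\mathcal E=E^{GG}_{k,m}\Omega_{(X,D)}$ and $\Omega=\Omega_X(\log D)$. Choose a rational $\delta>0$ such that, with $G=(1+\delta)E+\delta L$, the class $L_0=K_X+D-G$ is ample. Let
$$M=\frac{m}{2k}H_k,\qquad H_k=1+\frac12+\dots+\frac1k,$$
with $m$ sufficiently divisible. The symbol $o(\cdot)$ refers to letting $m\to\infty$ and then $k\to\infty$. The constants in $O(\cdot)$ do not depend on $k$ or $m$.

\emph{Step 1: concentration.} The rank $\rho$ of $\mathcal E$ is the number of pairs $\alpha,\beta\in\bN^k$ with $\sum j(\alpha_j+\beta_j)=m$. Give these pairs the uniform probability, and put $|\alpha|=\sum\alpha_j$. As $m\to\infty$, the points $(j\alpha_j/m,j\beta_j/m)_j$ equidistribute in the standard simplex. So $|\alpha|/M$ converges in law, with all its moments, to
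$$\frac{\sum_j e_j/j}{H_k}\cdot\frac{2k}{\sum_j(e_j+e'_j)},$$
where the $e_j,e_j'$ are independent exponential variables of mean $1$. As $k\to\infty$, both factors tend to $1$ in probability and stay bounded in each $L^p$, $p<\infty$. Hence
\begin{equation}\label{conc}
\sum_{\alpha,\beta}\big((|\alpha|-M)^4+(|\beta|-M)^4\big)=o(\rho M^4).
\end{equation}

\emph{Step 2: Riemann--Roch.} The graded bundle of $\mathcal E$ is the sum of the $S^{l_1}\Omega\otimes\dots\otimes S^{l_k}\Omega$ with $\sum jl_j=m$. Decompose it into summands $S^p\Omega\otimes(\det\Omega)^q$. The weights of the underlying representation of $GL_2$ are the pairs $(|\alpha|,|\beta|)$. On one summand the mean of $(|\alpha|-M)^2$ is $(q+p/2-M)^2+p(p+2)/12$. Thus, with $b=1+p+|q-M|$, we get $\sum(p+1)b^2=o(\rho M^2)$ from \eqref{conc}.

Twisted by $-MG$, the summand becomes
$$S^p\Omega\otimes\cO\big((q-M)(K_X+D)+ML_0\big).$$
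Its Euler characteristic is $(p+1)(\frac12M^2L_0^2+O(Mb+b^2))$. Its $h^2$ is $(p+1)O(b^2)$. To see this, use Serre duality, the effectivity of $ML_0$, and a fixed injection of sheaves $\Omega^*\to H^{\oplus2}$ with $H$ a line bundle. Since $h^0\ge\chi-h^2$, and $h^2$ is subadditive in filtrations,
\begin{equation}\label{rr}
h^0(X,\mathcal E(-MG))\ge\big(\tfrac12L_0^2-o(1)\big)\rho M^2 .
\end{equation}

\emph{Step 3: conditions along a component.} Fix $i$ and an integer $\mu\ge1/a_i$. Take local coordinates $(x,w)$ adapted to $D$, with $D_i=\{x=0\}$. Put
$$U_j=\frac{d^j(x^{1/\mu})}{x^{1/\mu}},\qquad W_j=d^jw,$$
with $d^j\log w$ in place of $d^jw$ in a chart centred at a crossing. These freely generate the algebra of logarithmic jet differentials. Let $\mathcal F_\ell$ be the submodule generated by the monomials $x^jU^\alpha W^\beta$ with $j\ge0$ and $|\alpha|-j\mu\le\ell$.

By Leibniz' rule, $d^jx$ is $x$ times a polynomial of degree at most $\mu$ in $U$. So $d^jh\in\mathcal F_0$ for every holomorphic function $h$, and modulo $x$ it involves only $W_1,\dots,W_j$. The generators attached to other coordinates therefore satisfy $\widetilde U_j\in\mathcal F_1$ and $\widetilde W_j\in\mathcal F_0$. Hence $\mathcal F_\ell$ defines a subsheaf of $\mathcal E$, equal to $\mathcal E$ off $D_i$.

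Order the monomials $U^\alpha W^\beta$ first by $|\alpha|$, and then lexicographically with $U_k\succ\dots\succ U_1\succ W_k\succ\dots\succ W_1$. Modulo $x$, the leading term of $\widetilde U_j$ is $U_j$. That of $\widetilde W_j$ is $W_j$ times a transition function of $(K_X+D)|_{D_i}$. Filter $\mathcal E/\mathcal F_\ell$ by the powers of $x$ and then by this order. The quotients are the line bundles $\cO_{D_i}(|\beta|(K_X+D)-jD_i)$, one for each $(j,\alpha,\beta)$ with $|\alpha|>\ell+j\mu$.

Take $\ell=(1+\delta)Ma_i\mu$. It follows that the sections of $\mathcal F_\ell(-MG)$ have codimension
\begin{equation}\label{codim}
O\Big(\sum_{|\alpha|>\ell}(|\alpha|+|\beta|)^2\Big)
\end{equation}
in $H^0(\mathcal E(-MG))$, uniformly in $\mu$. Along a germ meeting $D_i$ to order $\mu$ at a smooth point of $D$, the $U_j$ have at most simple poles and the $W_j$ are holomorphic. So these sections have a pole of order at most $\ell$ along the germ.

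\emph{Step 4: conditions at a crossing.} Let $x_1x_2=0$ be a crossing with weights $a_1,a_2$. Let $\mu_1,\mu_2\ge1$ be integers and $\ell=(1+\delta)M(a_1\mu_1+a_2\mu_2)$. Use the generators
$$U_j=\frac{d^j(x_1^{1/\mu_1})}{x_1^{1/\mu_1}},\qquad W_j=d^j\Big(\log x_2-\frac{\mu_2}{\mu_1}\log x_1\Big).$$
Whenever $|\alpha|>\ell$, require the coefficient of $U^\alpha W^\beta$ to vanish to order $|\alpha|$ at the crossing. The number of conditions is again bounded by \eqref{codim}. The pole along a germ with multiplicities $(\mu_1,\mu_2)$ then has order at most $\ell$.

\emph{Step 5: conclusion.} In both steps $\ell\ge(1+\delta)M$. A given pair $(\alpha,\beta)$ has $|\alpha|>\ell$ for only $O(|\alpha|^2/M^2)$ choices of the multiplicities, because the weights are positive. By \eqref{conc}, the total number of conditions is
$$O\Big(M^{-2}\sum_{|\alpha|>(1+\delta)M}(|\alpha|+|\beta|)^4\Big)=o(\rho M^2).$$
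By \eqref{rr}, some non-zero section satisfies all of them. Its product with the canonical section of $(1+\delta)ME$ is the required $P$, with $A=\cO(\delta ML)$.
\end{proof}

\section{Negative curvature near the boundary}

Let $(X,D,E)$ be a weighted pair and $\omega$ a K\"ahler form. Choose hermitian metrics on the $\cO(D_i)$, with canonical sections $s_i$, and put $\|s_E\|=\prod\|s_i\|^{a_i}$. For an integer $q\ge2$, a \emph{root chart} is obtained from a chart adapted to $D$ by writing each local equation of a component as $x=\xi^q$. For $C$ large,
$$\omega_q=C\omega+\sum_i dd^c\|s_i\|^{2/q}$$
is a smooth K\"ahler form in root charts. The next construction is in the spirit of Grauert and Reckziegel \cite{GR}.

\begin{proposition}\label{metric}
Let $\theta$ be a smooth closed real $(1,1)$-form in the class of $L$. For all large $q$ there are a neighbourhood $U$ of $D$ and a hermitian metric $\gamma$ on $X\setminus D$, comparable with $\|s_E\|^2\omega_q$, such that
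$$dd^c\log|f'|_\gamma^2\ge f^*(\theta-\omega)$$
as currents, for every non-constant admissible $f:\bD\to U$.
\end{proposition}

Let $f$ be any germ with $f(0)\in D$ and image not in $D$. Put $e=\ord_0f^*E$ and $\mu=\ord_0f^*D$. The comparison with $\|s_E\|^2\omega_q$ gives, near $0$,
\begin{equation}\label{order}
c|z|^{e-1+\mu/q}\le|f'(z)|_\gamma\le C|z|^{e-1+1/q}.
\end{equation}
Thus $|f'|_\gamma$ extends continuously by zero to $f^{-1}(D)$ when $f$ is admissible.

\begin{proof}
Let $\theta_0=\theta+\sum a_ic_1(\cO(D_i),\|\cdot\|)$, a form in the class of $K_X+D$. Let $n_i$ be the number of crossings on $D_i$. Take $q$ so large that all the numbers $\eta_i=n_i/(q\int_{D_i}\omega)$ are at most $1/3$. By adjunction,
$$\int_{D_i}(\theta_0-\eta_i\omega)=2g(D_i)-2+(1-1/q)n_i .$$
So $D_i$ carries a metric $h_i=e^{\psi_i}|d\xi|^2$, with $\psi_i$ smooth and $dd^c\psi_i=\theta_0-\eta_i\omega$. Here $\xi$ is a local coordinate on $D_i$, or the $q$-th root of one at a crossing.

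Near a crossing of $D_1=\{\xi_1=0\}$ and $D_2=\{\xi_2=0\}$, extend $\psi_i$ to a local potential of $\theta_0-\eta_i\omega$ on $X$, and put
$$h=e^{\psi_1}|d\xi_2|^2+e^{\psi_2}|d\xi_1|^2 .$$
The logarithm of a sum of exponentials of subharmonic functions is subharmonic. Hence $dd^c\log|f'|_h^2\ge f^*(\theta_0-\omega/3)$ off $D$. By a partition of unity we obtain a metric $h$, smooth in root charts, which induces $h_i$ on each $D_i$ and has the above form on an open neighbourhood $U_0$ of the crossings.

Work in a root chart at a point of $D\setminus U_0$, and view $(1,1)$-forms as functions on tangent vectors. The Gauss equation gives $dd^c\log|f'|^2_h\ge\kappa(f')$, where $\kappa(v)$ is a negative constant times $|v|_h^2$ times the holomorphic sectional curvature. Equality holds for curves whose second fundamental form vanishes. This is the case for $\{\xi=0\}$, the fixed curve of the isometry $\xi\mapsto e^{2\pi i/q}\xi$. So on non-zero vectors tangent to $D_i$ we have
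$$\kappa-\theta_0+\omega=(1-\eta_i)\omega>0 .$$

Let $\sigma=\prod\|s_i\|^{2/q}$. At the points of $D\setminus U_0$, the form $dd^c\sigma$ is a positive multiple of $|d\xi|^2$. By compactness, for $\Lambda$ large, $\kappa+\Lambda dd^c\sigma>\theta_0-\omega$ on all unit vectors over a neighbourhood of $D\setminus U_0$. Moreover $dd^c\sigma\ge\sigma\, dd^c\log\sigma\ge-C\sigma\omega$ off $D$, so that $\Lambda dd^c\sigma\ge-\omega/3$ near $D$. This takes care of $U_0$. Therefore $\gamma=\|s_E\|^2e^{\Lambda\sigma}h$ satisfies the inequality on $f^{-1}(U\setminus D)$, for $U$ small. The inequality extends across the discrete set $f^{-1}(D)$, since $|f'|_\gamma$ is locally bounded by \eqref{order}.
\end{proof}

\section{Contact between solutions of a differential equation}

Fix integers $k,\mu\ge1$ and put $\vartheta=\frac t\mu\frac d{dt}$. For $H\in\bC[x,u_0,\dots,u_k]$ and a Puiseux series $y(t)$, write
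$$H[y]=H(t^\mu,y,\vartheta y,\dots,\vartheta^ky).$$
Fix such a polynomial $\Phi$, and put $\Phi_j=\partial\Phi/\partial u_j$. Let $\mathcal S$ be the set of $y\in\bC[[t]]$ with $\Phi[y]=0$. Let $\mathcal S_J$ be the set of $y\in\mathcal S$ for which there is a Puiseux series $\tilde y\ne y$ with $\Phi[\tilde y]=0$ and $\ord(\tilde y-y)\ge J$.

\begin{proposition}\label{rare}
Let $\nu$ be a finite, finitely additive positive measure on all subsets of $\mathcal S$. Suppose that there is $C$ such that
\begin{equation}\label{liou}
\nu\{y:\ord H[y]\ge n\}\le C\deg H/n\qquad(n\ge1)
\end{equation}
for $H=\Phi_k\neq0$ and for all non-zero $H\in\bC[x,u_0,\dots,u_{k-1}]$. Then $\nu(\mathcal S_J)\to0$ as $J\to\infty$.
\end{proposition}

The proof uses auxiliary polynomials, together with a classical estimate of denominators (compare \cite{Mah}).

\begin{proof}
Suppose not. Replace $\nu$ by the smaller measure $\lim_J\nu(\,\cdot\cap\mathcal S_J)$, which is non-zero and is carried by each $\mathcal S_J$. By \eqref{liou} for $\Phi_k$, the function $\min_j\ord\Phi_j[y]$ takes some finite value $s$ on a set of positive measure. Restrict $\nu$ to this set.

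Write $y=\sum c_mt^m$. Let $\phi_j$ be the coefficient of $t^s$ in $\Phi_j[y]$. It is a polynomial in $c_0,\dots,c_s$ of degree at most $e=\deg\Phi$. The indicial polynomial $I_y(m)=\sum_j\phi_j(m/\mu)^j$ is non-zero, of degree at most $k$. If $\tilde y=y+ct^m+\cdots$ with $m>s$, Taylor's formula gives
$$\Phi[\tilde y]=cI_y(m)t^{m+s}+\text{terms of higher order}.$$
It follows that
\begin{equation}\label{root}
\text{for each $J$ and almost every $y$, $I_y$ has a real root $\ge J$.}
\end{equation}
Taking for $\tilde y$ a truncation of $y$, we also get, for integers $m>s$,
\begin{equation}\label{rec}
-I_y(m)c_m=\text{coefficient of $t^{m+s}$ in }\Phi\Big[\sum_{i<m}c_it^i\Big].
\end{equation}

\emph{A generic solution.} Choose an irreducible closed subvariety $W_0\subset\bC^{s+1}$ of least dimension such that the set $\{(c_0,\dots,c_s)\in W_0\}$ has positive measure. Restrict $\nu$ to this set. Proper subvarieties of $W_0$ now have measure zero. The $\phi_j$ define a non-zero polynomial $I\in\bC(W_0)[m]$. Fix an integer $N>s$ larger than all its integer roots.

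Choose $W\subset W_0\times\bC^{N-s}$ in the same way for $(c_0,\dots,c_N)$, and restrict $\nu$ again. Then $W$ dominates $W_0$, so $I(m)\ne0$ in $\bC(W)$ for $m>N$. Thus \eqref{rec} defines a series $y_W=\sum c_mt^m\in\bC(W)[[t]]$. For each $n$ and almost every $y$, the first $n$ coefficients of $y$ are the values of those of $y_W$ at the corresponding point of $W$. Hence $\Phi[y_W]=0$, the indicial polynomial of $y_W$ is $I$, and by \eqref{liou}
\begin{equation}\label{lin}
\ord H[y_W]\le C'\deg H\qquad\text{for }0\ne H\in\bC[x,u_0,\dots,u_{k-1}].
\end{equation}

\emph{Denominators.} We claim that, for $w\ge1$, $c_{N+w}$ is a $\bC$-linear combination of fractions
$$\frac{\text{a monomial of degree $\le ew$ in }c_0,\dots,c_N}{\prod_{j\ge1}I(N+j)^{n_j}},\qquad 0\le n_j\le w/j .$$
Put $m=N+w$. The right side of \eqref{rec} is a combination of products $c_{i_1}\cdots c_{i_r}$ with $r\le e$, $i_\lambda<m$ and $\sum i_\lambda\le m+s$. Each of them has $\sum(i_\lambda-N)^+\le w-1$. This is clear if at most one index exceeds $N$, and otherwise the sum is at most $m+s-2N$. By induction, the numerators in the product have degree at most $e(w-1)+e$, and the exponents satisfy $n_j\le(w-1)/j$. In particular $n_w=0$. Division by $I(N+w)$ proves the claim.

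Let $\ell$ be large and $n=\lceil C'\ell\rceil$. By \eqref{lin}, a polynomial $H\in\bC[x,u_0,\dots,u_{k-1}]$ of degree at most $\ell$ is determined by the coefficients of $t^0,\dots,t^n$ in $H[y_W]$. By the claim, multiplication by $\prod_{j\le n}I(N+j)^{\lfloor n/j\rfloor}$ turns these coefficients into polynomial functions on $W$ of degree $O(\ell\log\ell)$. Comparing dimensions gives
$$\ell^{k+1}=O\big(\ell\,(\ell\log\ell)^{\dim W}\big),$$
and so $\dim W\ge k$.

\emph{Conclusion.} Apply a $\bC$-derivation of $\bC(W)$ to the coefficients of $y_W$. The result $v$ solves $\sum_j\Phi_j[y_W]\vartheta^jv=0$. The map from derivations to solutions is $\bC(W)$-linear, and it is injective because $c_0,\dots,c_N$ generate the field. So there are power series solutions of $k$ distinct orders $m_1,\dots,m_k$, and each $m_i$ is a root of $I$. The equations $I(m_i)=0$ hold on all of $W$. Thus, for almost every $y$, the roots of $I_y$ are exactly $m_1,\dots,m_k$. This contradicts \eqref{root}.
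\end{proof}

\section{Limits of orbifold discs}

In this section $(X,D,E)$ is normalized, and areas are measured with a K\"ahler form $\omega$ in the class of $L$.

\subsection{Bubbles}
We recall Gromov's compactness theorem (\cite{PW}, \cite[Chapters 4, 5]{MS}). Let $f_n:\bD_{r_n}\to X$ be holomorphic maps, with $r_n\to\infty$ and with bounded areas on each compact set. After extraction, they converge to a holomorphic map $g:\bC\to X$, locally uniformly off a closed discrete set $S$. To each $p\in S$ is attached a non-empty finite family of non-constant maps $\bP^1\to X$, the \emph{bubbles}. Let $\Gamma_p$ be the union of their images and $\beta_p$ the sum of their areas. Then:
\begin{itemize}
\item each bubble is the limit, off a finite set, of maps $f_n(z_n+\rho_nz)$ with $z_n\to p$ and $\rho_n\to0$;
\item $f_n^*\omega\to g^*\omega+\sum\beta_p\delta_p$ weakly;
\item $g(p)\in\Gamma_p$, and each neighbourhood of $\Gamma_p$ contains $f_n(p+\bD_r)$ for some $r>0$ and all large $n$.
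\end{itemize}

\begin{definition}
A \emph{limit curve} is an entire curve $g$, with image not in $D$, together with such a sequence of admissible maps $f_n$. It is \emph{reduced} if no $\Gamma_p$ contains $g(\bC)$.
\end{definition}

A bubble which is not contained in $D$ is itself a limit curve. By Hurwitz' theorem, a limit curve is admissible outside $S$. At the points of $S$ we have the following substitute.

\begin{lemma}\label{bubble}
Let $g$ be a limit curve and $p\in S$. Let $(X',D',E')$ be a modification such that $\pi(D')$ contains $\Gamma_p$ but not $g(\bC)$. Then
$$\ord_p\tilde g^*E'\ge1+\beta_p .$$
\end{lemma}

\begin{proof}
Choose an effective exceptional $\bQ$-divisor $F$ and a K\"ahler form $\omega'$ in the class $\pi^*L-F$. Let $0<\eps<1$ be rational. Apply Proposition \ref{metric} to $(X',D',E'+\eps F)$, with $\theta=(1-\eps)\pi^*\omega+\eps\omega'$ and the K\"ahler form $\eps\omega'$. On a small disc around $p$, the lifts $\tilde f_n$ take their values in $U$ for large $n$. So the functions $v_n=\log|\tilde f_n'|^2_\gamma$ satisfy $dd^cv_n\ge(1-\eps)f_n^*\omega$ there.

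If the disc is small enough, $v_n\to v=\log|\tilde g'|^2_\gamma$ locally uniformly off $p$. By the maximum principle the $v_n$ are uniformly bounded above near $p$, so they converge in $L^1_{\rm loc}$. Hence $dd^cv\ge(1-\eps)\beta_p\delta_p$. The lower bound in \eqref{order} now gives
$$\ord_p\tilde g^*(E'+\eps F)-1+\frac1q\ord_p\tilde g^*D'\ge(1-\eps)\beta_p .$$
Let $q\to\infty$, and then $\eps\to0$.
\end{proof}

Let $\mathcal C_B$ be the set of Zariski closures of the limit curves such that $\limsup_n\int_{\bD_R}f_n^*\omega\le B$ for all $R$. These have finite area, so the members of $\mathcal C_B$ are rational curves. If $\beta_p\le B$, every component of $\Gamma_p$ belongs to $\mathcal C_B$ or lies in $D$.

\begin{lemma}\label{finite}
Each $\mathcal C_B$ is finite. Every limit curve has the same Zariski closure as a reduced one.
\end{lemma}

\begin{proof}
Let $\tau>0$ be a lower bound for the areas of compact curves in $X$. Then $\mathcal C_B=\emptyset$ for $B<\tau$. A limit curve $g$ as in the definition of $\mathcal C_B$ has all $\beta_p\le B-\tau$. Suppose that $\mathcal C_{B-\tau}$ is finite, and take a modification such that $\pi(D')$ contains its members. By Lemma \ref{bubble}, either $g$ lies in $\pi(D')$ or $\tilde g$ is admissible. By Lemma \ref{bad}, $\mathcal C_B$ is finite.

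If a limit curve is not reduced, its closure belongs to $\mathcal C_{j\tau}$ for some integer $j$. For the least such $j$, the limit curve that puts it in $\mathcal C_{j\tau}$ is reduced.
\end{proof}

\subsection{Large bubbles force high contact}
Let $P$ and $A$ be given by Theorem \ref{jet}. Choose an affine open set $V\subset X$ which meets every $D_i$, on which $A$ is trivial, and which has \'etale coordinates $(x,y)$ with $D\cap V=\{x=0\}$. The set $D\setminus V$ is finite.

Suppose that a limit curve $g$ is not admissible at $p$, and that $g(p)\in V$. Then $p\in S$, and $\mu=\ord_pg^*D$ is at most $\mu_0=\max_i 1/a_i$. In a suitable parameter at $p$ we can write $g=(t^\mu,y(t))$.

\begin{lemma}\label{contact}
If $g$ is reduced, some component of $\Gamma_p$ not contained in $D$ has a branch $(t^\mu,\tilde y(t))$ at $g(p)$, with $\tilde y$ a Puiseux series, such that
$$\beta_p/\mu^2-1\le\ord(\tilde y-y)<\infty .$$
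\end{lemma}

\begin{proof}
Let $\Gamma$ be the union of the components of $\Gamma_p$ not in $D$. Put $X_0=X$ and $o_0=g(p)$, and let $F_0$ be the component of $D$ through $o_0$. Let $X_{j+1}\to X_j$ be the blow-up of $o_j$, with exceptional curve $F_{j+1}$. Let $g_j$ be the lift of $g$ to $X_j$, and $o_j=g_j(p)\in F_j$. Since $x$ vanishes on $F_j$ and $\ord_p(x\circ g)=\mu$, we have
$$\ord_pg_j^*F_j\le\mu,\qquad \ord_{F_j}x\le\mu .$$

As $g(\bC)\not\subset\Gamma$, there is a least $n$ such that $o_n$ is not on the strict transform of $\Gamma$. Complete $X_n$ to a log resolution of $D\cup\Gamma$ by blow-ups away from $o_n$. Each of the first $n$ blow-ups adds at most its exceptional curve to the pull-back of the weights. So Lemma \ref{bubble} gives $1+\beta_p\le\ord_pg^*E+n\mu$, whence $n>\beta_p/\mu$.

Let $Q(x,u)$ be the germ at $o_0$ defined by $Q(t^\mu,u)=\prod_{\zeta^\mu=1}(u-y(\zeta t))$, where $u$ stands for the second coordinate. It vanishes along $g$, so $\ord_{F_j}Q\ge j$ by induction on $j$. If the strict transform of $F_j$ passes through $o_{n-1}$, it passes through $o_j,\dots,o_{n-1}$, and then $n-j\le\ord_pg_j^*F_j\le\mu$. It follows that $Q^\mu/x^{n-\mu}$ is holomorphic at $o_{n-1}$.

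Some branch $(t^\mu,\tilde y(t))$ of $\Gamma$ has a strict transform through $o_{n-1}$. Along it, $\ord_tQ\ge n-\mu$. So one of the $\mu$ factors of $Q$ has order at least $n/\mu-1$. Replacing $t$ by $\zeta^{-1}t$ in $\tilde y$ gives the lower bound. The order is finite because $g(\bC)\not\subset\Gamma$.
\end{proof}

\subsection{Degeneracy of limit curves}
Let $\mathcal L$ be the set of reduced limit curves which meet $V$ and on which $x$ is not constant. Along $g\in\mathcal L$, the expressions $u_j=(x\frac d{dx})^jy$ are meromorphic functions on $\bC$. So every $H\in\bC[x,u_0,u_1,\dots]$ gives a meromorphic function $H[g]$. In a parameter with $g=(t^\mu,y(t))$, this is the series $H[y]$ of section 5.

\begin{lemma}\label{ode}
There is a non-zero polynomial $H$ with $H[g]\equiv0$ for all $g\in\mathcal L$.
\end{lemma}

\begin{proof}
Let $g$ be a limit curve, and give $A$ a metric of positive curvature. The functions $\log\|P(f_n)\|$ are subharmonic. By the maximum principle on small circles, $P(g)$ is locally bounded, hence holomorphic. If it were not zero, Jensen's formula would give
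$$T_g(r,A)\le\int_0^{2\pi}\log\|P(g)(re^{i\theta})\|\frac{d\theta}{2\pi}+O(1).$$
By the lemma on the logarithmic derivative, the right side is $o(T_g(r,A))$ outside a set of finite measure, as in the usual vanishing theorem \cite{DL}. So $P(g)\equiv0$. The same holds for $g\circ\phi$, for every non-constant polynomial $\phi$, since it is the limit of the admissible maps $f_n\circ\phi$.

On $V$, $P$ is a polynomial in the $d^j\log x$ and $d^jy$ with coefficients in $\cO(V)$. Fix $b\in\bC^k$ with $b_1\ne0$. At a general point of $g\in\mathcal L$ we can choose $\phi$ so that $d^j\log x=b_j$ for $j\le k$. Then $d^jy$ equals $b_1^ju_j$ plus a linear combination of $u_1,\dots,u_{j-1}$ depending only on $b$. For general $b$, this substitution turns $P$ into a non-zero element $P_b$ of $\cO(V)[u_1,\dots,u_k]$ which vanishes along all $g\in\mathcal L$. This element is algebraic over $\bC[x,u_0,\dots,u_k]$. Take for $H$ the constant term of an equation of least degree for $P_b$.
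\end{proof}

\begin{theorem}\label{limits}
All limit curves lie in one proper algebraic subset of $X$.
\end{theorem}

\begin{proof}
By Lemma \ref{finite} we need only consider reduced limit curves. Those not in $\mathcal L$ avoid $D\cap V$. They become admissible on the blow-up of $D\setminus V$, and Lemma \ref{bad} applies to them.

By Lemma \ref{ode}, there is a least $k$ such that some non-zero $\Phi\in\bC[x,u_0,\dots,u_k]$ vanishes along all $g\in\mathcal L$. If $k=0$ we are done. Suppose $k\ge1$, and choose $\Phi$ of least degree in $u_k$. For non-zero $H\in\bC[x,u_0,\dots,u_{k-1}]$, the sets
$$\{g\in\mathcal L:(H\Phi_k)[g]\not\equiv0\}$$
are then non-empty, and they are stable under finite intersections. Let $\mathfrak V$ be an ultrafilter on $\mathcal L$ containing them. Taking $H\in\bC[x,u_0]$, we see that $\mathfrak V$-almost no $g$ lies in a given proper subvariety. Let $\mathfrak U$ be an ultrafilter on $[1,\infty)$ containing the complements of the sets of finite measure.

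Let $\mathcal P$ be the set of pairs $(g,p)$ such that $g\in\mathcal L$, $g(p)\in V$ and $g$ is not admissible at $p$. For $\mathcal Q\subset\mathcal P$ put
$$\nu(\mathcal Q)=\lim_{g\to\mathfrak V}\ \lim_{r\to\mathfrak U}\ \frac{N(r,\{p:(g,p)\in\mathcal Q\})}{T_g(r,L)} .$$
This is a finitely additive measure, and it is finite by the first main theorem for $D$. We estimate the measure of $\mathcal P_B=\{(g,p)\in\mathcal P:\beta_p>B\}$ in two ways.

First, take a modification which blows up the points of $D\setminus V$ and such that $\pi(D')$ contains the finitely many members of $\mathcal C_B$. If $g$ is not contained in $\pi(D')$, Lemma \ref{bubble} shows that $\tilde g$ is admissible at every $p$ with $(g,p)\notin\mathcal P_B$. Lemma \ref{bad}, applied to this modification, gives
\begin{equation}\label{half}
\nu(\mathcal P_B)\ge1/2\qquad\text{for every }B.
\end{equation}

Second, fix $\mu\le\mu_0$. To each $(g,p)\in\mathcal P$ with $\ord_pg^*D=\mu$, attach a series $y\in\mathcal S$ such that $g=(t^\mu,y(t))$ near $p$. Let $\nu_\mu$ be the resulting image of $\nu$ on $\mathcal S$. Recall that $T(r,h')\le(2+o(1))T(r,h)$ outside a set of finite measure, for every non-constant meromorphic $h$. Applying this $k$ times, we get
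$$T(r,H[g])\le C\deg H\cdot T_g(r,L)+O(1)$$
outside such a set, for $H\in\bC[x,u_0,\dots,u_k]$, with $C$ independent of $g$ and $H$. When $H[g]\not\equiv0$, this bounds the counting function of its zeros, with multiplicities. By the choice of $\mathfrak V$, the measure $\nu_\mu$ satisfies \eqref{liou}.

The branch $\tilde y$ of Lemma \ref{contact} lies on the closure of a limit curve, on which $x$ is not constant. By Lemma \ref{finite} this is also the closure of a member of $\mathcal L$. Hence $\Phi[\tilde y]=0$, and
$$\nu(\mathcal P_B)\le\sum_{\mu\le\mu_0}\nu_\mu(\mathcal S_{B/\mu^2-1}).$$
By Proposition \ref{rare}, the right side tends to $0$ as $B\to\infty$. This contradicts \eqref{half}.
\end{proof}

\section{The smooth case}

\begin{proof}[Proof of Theorem \ref{main}]
Assume that the pair is normalized. Let $Y$ be the union of $D$ and the Zariski closures of all limit curves. By Theorem \ref{limits}, these closures are finitely many rational or elliptic curves. Take a log resolution of $Y$, with $D'=\pi^{-1}(Y)$. All the weights of $E'$ are positive. Choose an effective exceptional $F$ and a K\"ahler form $\omega'$ in the class $\pi^*L-F$. Apply Proposition \ref{metric} to $(X',D',E'+F)$, with $\theta=\omega'$ and the K\"ahler form $\omega'/2$. Outside $U$, the metric $\gamma$ has bounded curvature and is comparable with $\omega'$. Hence
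\begin{equation}\label{curv}
dd^c\log|\tilde f'|^2_\gamma\ge\tfrac12\tilde f^*\omega'-C_0\tilde f^*\gamma
\end{equation}
for every non-constant admissible $f$ with image not in $Y$.

We claim that $|\tilde f'(0)|_\gamma$ is bounded over all such $f:\bD\to X$. Suppose not. Rescale at a point where the continuous function $(\frac12-|z|)|\tilde f'(z)|_\gamma$ is largest on $\overline{\bD}_{1/2}$. We obtain admissible maps $f_n:\bD_{r_n}\to X$, with $r_n\to\infty$, such that
$$|\tilde f_n'(0)|_\gamma=1,\qquad|\tilde f_n'|_\gamma\le2 .$$
By \eqref{curv} there is $C_1$ such that the functions $v_n=\log|\tilde f'_n|^2_\gamma+C_1|z|^2$ satisfy $dd^cv_n\ge\frac12\tilde f_n^*\omega'$. They vanish at $0$ and are locally uniformly bounded above, so they are bounded in $L^1_{\rm loc}$. Therefore the masses of $\tilde f_n^*\omega'$ are locally bounded. So are those of $\tilde f_n^*\omega_q$, because $\omega_q$ differs from a multiple of $\omega'$ by the $dd^c$ of a bounded function.

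Gromov's theorem now gives a limit $g$ of the $f_n$. By the definition of $Y$, either $g(\bC)\subset Y$ or $g$ is a constant outside $Y$. Let $K$ be a closed disc containing no bubbling point. In the first case $\|s_{E'+F}\|\circ\tilde f_n\to0$ uniformly on $K$. In the second, $|\tilde f'_n|_\gamma\to0$ uniformly on $K$. In both cases $\int_Ke^{v_n}\to0$. By Jensen's inequality, this contradicts the boundedness of $v_n$ in $L^1(K)$.

The claim gives \eqref{schwarz}, because $\gamma\ge c\dist(\pi(\cdot),Y)^{2N}\pi^*\omega$ for some $N$ and $c>0$.

Finally, let $f:\bD^*\to X$ be non-constant and admissible, with image not in $Y$. The claim, applied on the universal cover, gives $|\tilde f'|^2_\gamma\le C/(|z|\log|z|)^2$. By \eqref{curv}, for $C_2$ large the function
$$v=\log|z\tilde f'|^2_\gamma-C_2\log(-\log|z|)$$
satisfies $dd^cv\ge\frac12\tilde f^*\omega'$. It is bounded above near $0$, so it extends as a subharmonic function. Thus $f$ has finite area near $0$, and it extends holomorphically.
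\end{proof}

\begin{proof}[Proof of Theorem A]
Statements (1) and (3) follow from Example \ref{orb} and Theorem \ref{main}. Let $\delta$ be the length pseudodistance of the continuous pseudometric $\dist(\cdot,Y)^N\|\cdot\|$. By (1) and the homogeneity of the disc, $\delta\le C\,d_{(X,\Delta)}$. This gives (2).

It remains to describe $Y$. Besides $\Supp\Delta$ and the images of the limit curves, it contains only the support of the divisor $F_0$ in Lemma \ref{norm}. We can take $F_0$ supported on the curves contracted to points of the log canonical model of $(X,\Delta)$. These curves are rational or elliptic, by the classification of log canonical surface singularities \cite[\S4.1]{KM}.
\end{proof}

\begin{example}
Let $C\subset\bP^2$ be a normal crossing curve of degree $d$. Theorem A applies to $(\bP^2,(1-\frac1m)C)$ as soon as $d(1-\frac1m)>3$. For $m=2$ it gives a Landau type theorem for the discs which are everywhere tangent to a smooth curve of degree at least $7$. For two quintics, the example of \cite[\S5]{Rou} takes $m=69$, while Theorem A allows every $m\ge2$.
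\end{example}

\section{The singular case}

Let $(X,\Delta)$ be as in Theorem B. Near a point outside $\lfloor\Delta\rfloor$, it is the quotient of $(\bC^2,0)$ by a finite group $G\subset GL_2(\bC)$, and $\Delta$ is the branch divisor. Following \cite[\S3.2]{Rou}, a non-classical orbifold morphism is a map which pulls back the $G$-invariant symmetric differentials to holomorphic ones. It avoids $\lfloor\Delta\rfloor$, and its image is not in $\Supp\Delta$. Where $X$ and $\Supp\Delta$ are smooth, this is the condition on multiplicities. Norms and distances are taken in a projective embedding.

\begin{proof}[Proof of Theorem B]
Let $\Sigma$ be the finite set of points outside $\lfloor\Delta\rfloor$ at which $X$ or $\Supp\Delta$ is singular. At $o\in\Sigma$, let $\xi=(\xi_1,\xi_2)$ be the coordinates of $\bC^2$ and $n=|G|$. Let $I_o$ be the ideal generated by the invariant homogeneous polynomials $Q$ of degree $n$. These include the norms of the linear forms, so their only common zero is the origin.

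Take a log resolution $\pi:X'\to X$ which is an isomorphism outside $\Sigma\cup\lfloor\Delta\rfloor$ and such that $I_o\cO_{X'}=\cO(-nH_o)$ for some $\bQ$-divisors $H_o$. Let $D'$ be the union of the exceptional locus and $\pi^{-1}(\Supp\Delta)$. Define $E'$ by $K_{X'}+D'-E'=\pi^*(K_X+\Delta)$. As $(X,\Delta)$ is log canonical, $(X',D',E')$ is a weighted pair of general type. By Theorem \ref{main}, it suffices to show that non-constant orbifold morphisms $f$ have admissible lifts. This is clear away from $\Sigma$.

Suppose that $f(0)=o\in\Sigma$, and let $\xi(t)$ be a multivalued lift of $f$. Each $Q(d\xi)$ is an invariant symmetric differential, so $\xi'(t)$ is bounded. Hence $\xi(t)=O(|t|)$, which means that $\ord_0\tilde f^*H_o\ge1$.

Let $\{z=0\}$ be a component of $\pi^{-1}(o)$, in coordinates $(z,w)$ at a general point, and let $h$ be its coefficient in $H_o$. The $\xi_j$ are holomorphic functions of $w$ and of a root of $z$, and they are $O(|z|^h)$. Therefore
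$$d\xi_1\wedge d\xi_2=O(|z|^{2h})\,\frac{dz}z\wedge dw .$$
Since $(d\xi_1\wedge d\xi_2)^n$ generates $n(K_X+\Delta)$, we get $E'\ge2H_o$. So $\tilde f$ is admissible at $0$.
\end{proof}

\section{Applications to fibrations}

A fibration $\varphi:Z\dashrightarrow X$ is a dominant rational map with irreducible general fibre. It is of \emph{general type} if the saturation $\mathcal B$ of $\varphi^*K_X$ in $\Omega_Z^{\dim X}$ has Kodaira dimension $\dim X>0$. The manifold $Z$ is \emph{special} if it has no such fibration \cite{C04}.

\begin{proof}[Proof of Theorem C]
We may replace $X$ by a birational model. We may also blow up $Z$ along smooth centres. Indeed, the fibres of such a blow-up are projective spaces and every disc lifts, so the new Kobayashi pseudodistance is the pull-back of the old one. Thus, after each change of $X$, we can assume that $\varphi$ is a morphism.

Over the locus where $\varphi$ is smooth we have $\mathcal B=\varphi^*K_X$. So the sections of $\mathcal B^m$ form a space $\Lambda$ of rational $m$-canonical forms on $X$ with holomorphic pull-backs. Fix $m$ such that $\Lambda$ defines a generically finite map. Choose $X$ smooth and such that $\Lambda$ generates a line bundle $m(K_X+D-E)$, where $D$ has simple normal crossings and $E=\sum a_iD_i$. This line bundle is big, and the description persists under modifications.

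Let $G$ be a component of $\varphi^*D_i$ which dominates $D_i$, and let $e$ be its multiplicity. At a general point of $G$, the pull-back of the local generator $x^{ma_i}(\frac{dx}x\wedge dw)^m$ vanishes to order $m(ea_i-1)$. Hence
\begin{equation}\label{mult}
ea_i\ge1 .
\end{equation}
In particular, the weights are positive. After blowing up crossing points we may assume that $a_i+a_j\ge1$ at each crossing, and \eqref{mult} holds on the new model for the same reason.

Let $h$ be a disc in $Z$ such that $\varphi\circ h$ is not contained in $D$. By \eqref{mult}, $\varphi\circ h$ is admissible, except perhaps over the finitely many smooth points of $D$ that are images of components of $\varphi^{-1}(D)$. Its lift to the blow-up of these points is admissible. By Theorem \ref{main}, all the discs $\varphi\circ h$ satisfy \eqref{schwarz} for some $Y$. With $\delta$ as in the proof of Theorem A, we obtain $\delta(\varphi(p),\varphi(q))\le C\,d_Z(p,q)$. This proves the first assertion.

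A threefold which is neither special nor of general type has a fibration of general type onto a surface or onto a curve. In the first case we have just shown that $d_Z\not\equiv0$. In the second, the orbifold base is a hyperbolic orbifold curve \cite{CW}, and again $d_Z\not\equiv0$.
\end{proof}

\end{document}
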